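# The Pearcey line ensemble, and uniform convergence at cusps of skew plane partitions and lozenge tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Okounkov and Reshetikhin showed that the correlation functions of a random skew plane partition near a cusp converge to those of the Pearcey process. We prove that the rows themselves, with their deterministic labels, converge uniformly to a family of non-intersecting continuous curves with the Brownian Gibbs property. The back wall is arbitrary apart from the straight segment that creates the cusp. This constructs the Pearcey line ensemble, a problem left open by Tracy and Widom and by Huang, Yang and Zhang. The main tool is a general theorem for Gibbsian path families with no top or bottom curve, which also gives uniform convergence at cusps of lozenge tilings of polygons.

## 1. Introduction

### 1.1 Known results

Put $V_{t,x}(z)=-z^4/4+tz^2/2-xz$, and let $\mathsf n_t$ be the centred normal density of variance $t$. The extended Pearcey kernel is

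$$K(s,x;t,y)=R(s,x;t,y)-1_{s<t}\,\mathsf n_{t-s}(x-y),\qquad R=\frac1{(2\pi i)^2}\int_{\mathsf X}\int_{i\mathbb R}\frac{e^{V_{t,y}(z)-V_{s,x}(w)}}{z-w}\,dz\,dw. \tag{1}$$

The line $i\mathbb R$ is oriented upward. The contour $\mathsf X$ is the hyperbola $\operatorname{Re}w^2=1$, with its right branch oriented downward and its left branch upward. The *Pearcey process* is the family of random point measures $(\xi_t)_{t\in\mathbb R}$ whose joint law at finitely many times is determinantal with kernel $K$.

Okounkov and Reshetikhin [OR2] obtained this kernel at cusps of $q^{\mathrm{vol}}$-weighted skew plane partitions with finitely many corners. Mkrtchyan [M] extended their analysis to piecewise linear back walls. For non-intersecting Brownian motions the limit was proved by Tracy and Widom [TW] and, for general initial data, by Neuschel and Venker [NV]. Huang, Yang and Zhang [HYZ] proved it at the cusps of uniformly tiled simply connected polygons, under a genericity assumption.

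All these results concern unlabelled points at finitely many times. Tracy and Widom left open the construction of a process made of paths. Huang, Yang and Zhang named the expected object the *Pearcey line ensemble*. They raised the problems of constructing it, labelling its curves, proving its Brownian Gibbs property, and upgrading their theorem to convergence of paths.

Such a theory exists for the Airy line ensemble [CH, DNV, D+], and there is a Bessel line ensemble [W]. Those ensembles have an extreme curve, so the points at one time determine the labels. At a cusp there is no extreme curve. We solve the four problems; to my knowledge they were open.

### 1.2 New results

A *line ensemble* is a random family $X=(X_i)_{i\in\mathbb Z}$ of continuous functions $\mathbb R\to\mathbb R$ with $X_i\le X_{i+1}$. We write $X^n\Rightarrow X$ for convergence in law, each curve converging uniformly on compact sets. To *anchor* $X$ at $t_0$ is to shift its labels so that $X_0(t_0)<0\le X_1(t_0)$.

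Following [CH], $X$ has the *Brownian Gibbs property on* $[s,t]$ if the following holds for all $i\le j$. Given $X$ outside $\{i,\dots,j\}\times(s,t)$, the curves $X_i,\dots,X_j$ are independent Brownian bridges conditioned on $X_{i-1}<X_i<\dots<X_{j+1}$.

**Theorem A.** *There is a line ensemble $\mathcal P$, unique in law, such that $\big(\sum_i\delta_{\mathcal P_i(t)}\big)_t$ is the Pearcey process and, almost surely, $\mathcal P_0(t)\to-\infty$ and $\mathcal P_1(t)\to+\infty$ as $t\to+\infty$. Its curves almost surely never touch. It has the Brownian Gibbs property, with variance $1$, on every interval.*

**Skew plane partitions.** Let $q=e^{-r}$, with $r\downarrow0$ along a sequence. Let $\mu$ be a partition inside an $a\times b$ box, with $\mu,a,b$ depending on $r$. Let $\pi=(\pi_{j,c})$, for $1\le j\le a$ and $\mu_j<c\le b$, be a skew plane partition sampled with weight $q^{|\pi|}$.

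Put $m_j=\mu_j-j+\frac12$ and $\nu_r=r\sum_{j\le a}\delta_{rm_j}$. Assume that $ra\to A<\infty$, $rb\to B<\infty$ and $\nu_r\to\nu$ weakly. Thus $\nu$ has a density at most $1$ on $[-A,B]$. No rate of convergence and no further regularity is assumed. Set

$$h(s)=\frac1{e^s-1},\qquad g(u,\tau)=\int h(u-s)\,\nu(ds)+\int_\tau^Bh(s-u)\,ds,$$

and define $g_r$ in the same way from $\nu_r$ and $rb$. A *cusp* is a pair $\theta<\tau<B$ such that:

* a fixed neighbourhood of $\theta$ contains no $rm_j$, and $\nu((-\infty,\theta))>0$;
* $\partial_ug=\partial_u^2g=0$ at $(\theta,\tau)$.

These are the triple critical points of [OR2], up to transposing $\pi$.

Lemma 5 shows that $\kappa=-\partial_u^3g(\theta,\tau)/6$ is positive. Since also $\partial_\tau\partial_ug\ne0$, the equations $\partial_ug_r=\partial_u^2g_r=0$ have a locally unique solution $(\theta_r,\tau_r)\to(\theta,\tau)$. Define

$$p=h(\tau-\theta),\qquad p_r=h(\tau_r-\theta_r),\qquad \chi_r=g_r(\theta_r,\tau_r),\qquad d_r=\lfloor\tau_r/r\rfloor,$$

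$$\varepsilon=(r/\kappa)^{1/4},\qquad N=\frac1{p(1+p)\varepsilon^2},\qquad k=\#\{j:rm_j>\theta\}.$$

With $y_j(d)=\pi_{j,j+d}-j$, put

$$X^r_i(t)=\varepsilon\big(y_{k+1-i}(d_r-Nt)-\chi_r/r-p_rNt\big)\qquad(Nt\in\mathbb Z), \tag{2}$$

and interpolate linearly. For bounded $i$ and $t$ this is defined once $r$ is small.

**Theorem B.** *At every cusp, $X^r\Rightarrow\mathcal P$.*

**A general theorem.** Consider integer paths $\mathsf x_i(l)$, $i\in I$, $l\in J$. Here $I$ and $J$ are finite integer intervals, and $I$ may be random. We allow two types:

* *Bernoulli:* $\mathsf x_i(l+1)-\mathsf x_i(l)\in\{0,1\}$ and $\mathsf x_i(l)<\mathsf x_{i+1}(l)$;
* *geometric:* $\mathsf x_i(l)\le\mathsf x_i(l+1)<\mathsf x_{i+1}(l)$.

The family is *$q$-Gibbs* if the following holds whenever $i\le j$, $\ i-1,j+1\in I$, and $l<l'$ are in $J$. Given $I$ and all values outside $[i,j]\times(l,l')$, the values inside have law proportional to $q^{\sum\mathsf x}$ on the admissible configurations.

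Take a sequence of $q$-Gibbs families of one type, indexed by $n$, with deterministic parameters $q,N,\varepsilon,p_n,c_n$ depending on $n$. Assume that $J/N$ exhausts $\mathbb R$ and that

$$N\to\infty,\qquad|\log q|=O(N^{-2}),\qquad p_n\to p,\qquad N\varepsilon^2p(1\mp p)\to\sigma^2\in(0,\infty).$$

In the Bernoulli case $0<p<1$ and the sign is $-$. In the geometric case $p>0$ and the sign is $+$.

Put $X^n_i(t)=\varepsilon(\mathsf x_i(Nt)-c_n-p_nNt)$ at *lattice times* $t\in\mathbb Z/N$, and interpolate linearly. Let $[t]=\lfloor Nt+o_n\rfloor/N$, where $o_n$ is bounded; a ceiling would do equally well. Let $\xi^n_t=\sum_i\delta_{X^n_i([t])}$. The hypotheses are as follows.

**(H1)** $\xi^n_t\to\xi_t$ in law in the vague topology, jointly at any finite set of times.

**(H2)** $t\mapsto\xi_t$ is a vaguely continuous process of locally finite point measures. For each fixed $t$, almost surely, $\xi_t$ is simple, has no atom at $0$, and has infinitely many atoms on each half-line.

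**(H3)** In the geometric case only: $\mathbb P\big(\exists i:X_i^n(t)<x\le X^n_i(t+1/N)\big)\to0$, uniformly over bounded $x$ and bounded lattice times $t$.

**Theorem C.** *Assume (H1)–(H3) and fix $t_0$. Then $X^n$, anchored at $[t_0]$, converges in law to a line ensemble $X$, anchored at $t_0$, with $\sum_i\delta_{X_i(t)}=\xi_t$. The curves of $X$ never touch, and $X$ has the Brownian Gibbs property, with variance $\sigma^2$, on every $[s,t]\not\ni t_0$.*

Each fixed label exists with probability tending to $1$; missing curves may be defined arbitrarily.

We show that the Pearcey process satisfies (H2). The main theorem of [HYZ] provides (H1) in the following setting. Let $\mathfrak P$ be a rational polygon satisfying their assumptions, and tile $n\mathfrak P$ uniformly. Take an ordinary cusp of the arctic curve, that is, one interior to $\mathfrak P$ whose tangent is not a lattice direction. Take the family of Bernoulli paths that is absent from the frozen region at the cusp. Centre it along the tangent, and rescale time and space by suitable constant multiples of $n^{1/2}$ and $n^{1/4}$. Their theorem says that the resulting point processes converge to the Pearcey process at any finite set of times.

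**Corollary D.** *In this setting the rescaled paths, anchored at $[t_0]$, converge in law, uniformly on compact sets, to $\mathcal P$ anchored at $t_0$. If the anchoring time tends to $+\infty$ slowly enough, they converge to $\mathcal P$.*

The main new step is Lemma 2. Hypothesis (H1) cannot see curves that rush through the observation window between sampled times. But a curve descending into a gap has nothing below to hold it up, so the Gibbs property forces it to approach gradually. It then occupies the gap for a positive proportion of times, which (H1) does see.

## 2. Proof of Theorem C

### 2.1 A one-sided bound

**Lemma 1.** *Consider integer paths on $\{0,\dots,T\}$ with given endpoints and with steps in $\{0,1\}$, or with steps in $\mathbb Z_{\ge0}$. Let $S$ be the total increment and $\Lambda$ the chord. Let $\mathsf x$ have law proportional to $q^{\sum\mathsf x(l)}$ on the nonempty set $\Omega$ of such paths with $\phi_-\le\mathsf x\le\phi_+$ at interior times. If $\lambda\ge4$ and $\phi_-\le\Lambda+\lambda/4$, then*

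$$\mathbb P\big(\max(\mathsf x-\Lambda)>\lambda\big)\le Ce^{TS|\log q|}\,T^2(1+S/T)^4\lambda^{-4},$$

*with $C$ absolute. The same bound holds for $\max(\Lambda-\mathsf x)$ if instead $\phi_+\ge\Lambda-\lambda/4$.*

*Proof.* First take $q=1$ and no barriers. The steps $Y_l$ are exchangeable. Their $j$th factorial moment is at most $j!(S/T)^j$, so $\mathbb E(Y_1-S/T)^4\le C(1+S/T)^4$.

Put $D_l=\mathsf x(l)-\Lambda(l)$ and $m=\lfloor T/2\rfloor$. Condition on the multiset of steps. Sampling without replacement is dominated in convex order by sampling with replacement [H, Theorem 4], so $\mathbb ED_m^4\le CT^2(1+S/T)^4$. Moreover $D_l/(T-l)$ is a martingale. Doob's inequality on $[0,m]$ and time reversal give

$$\beta:=\mathbb P(\max|D|>\lambda/4)\le CT^2(1+S/T)^4\lambda^{-4}.$$

In general, replacing $q$ by $1$ costs a factor at most $e^{TS|\log q|}$. Let $\Omega'$ be the set of paths with both endpoints raised by $\lceil\lambda/2\rceil$, subject only to the barrier $\phi_-$. The minimum of a path in $\Omega$ and a path in $\Omega'$ lies in $\Omega$, and their maximum lies in $\Omega'$. Daykin's inequality $|\mathcal A||\mathcal B|\le|\mathcal A\vee\mathcal B||\mathcal A\wedge\mathcal B|$ for distributive lattices [AD] therefore shows that the uniform law on $\Omega'$ stochastically dominates that on $\Omega$.

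A raised path with $\max|D|\le\lambda/4$ lies between $\phi_-$ and $\Lambda+\lambda$. So for $q=1$ the probability in question is at most $\min(1,\beta/(1-\beta))\le2\beta$. The second bound is symmetric. ∎

### 2.2 Coupling and labels

By Skorokhod's theorem we may assume that $\xi^n_t\to\xi_t$ almost surely for all rational $t$. Then

$$\xi^n_t\to\xi_t\quad\text{in probability for every real }t. \tag{3}$$

Indeed, let $\mathrm d$ be a bounded metric for the vague topology. For rational $s$, the triangle inequality and (H1) give $\limsup\mathbb E\,\mathrm d(\xi^n_t,\xi_t)\le2\,\mathbb E\,\mathrm d(\xi_s,\xi_t)$. Now let $s\to t$.

By vague continuity, the set $\mathcal Z=\{(t,x):\xi_t(\{x\})>0\}$ is closed. Also $\xi_t((x,y))$ is locally constant in $t$ while $(t,x),(t,y)\notin\mathcal Z$. So there is a unique locally constant function $H:\mathbb R^2\setminus\mathcal Z\to\mathbb Z$ with

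$$H(t_0,0)=0,\qquad H(t,y)-H(t,x)=\xi_t((x,y))\quad(x<y).$$

To construct it, declare it constant along short horizontal segments missing $\mathcal Z$, and patch in $t$.

Define $X_i(t)=\inf\{x:H(t,x)\ge i\}\in[-\infty,\infty]$. Off $\mathcal Z$ we have $X_i(t)<x$ if $H(t,x)\ge i$, and $X_i(t)>x$ otherwise. Hence the $X_i$ are continuous with values in $[-\infty,\infty]$, and their finite values list the atoms of $\xi_t$. At each fixed time they are almost surely all finite.

Anchor $X^n$ at $[t_0]$ and set

$$H^n(t,x)=\#\{i:X^n_i(t)<x\}-\#\{i:X^n_i([t_0])<0\}.$$

An existing curve satisfies $X^n_i(t)<x$ exactly when $H^n(t,x)\ge i$.

### 2.3 Gaps of the limit are not crossed

**Lemma 2.** *Let $\Sigma=[s_1,s_2]\times\{x\}$, and let $\mathcal V_n$ be the event that some curve of $X^n$ meets $\Sigma$. Then $\mathbb P(\mathcal V_n,\ \Sigma\cap\mathcal Z=\emptyset)\to0$.*

*Proof.* For $0<\eta<1$, let $\mathcal E$ be the event that $\mathcal Z$ misses $[s_1-\eta,s_2+\eta]\times[x-\eta,x+\eta]$. Since $\mathcal Z$ is closed, it suffices to prove $\mathbb P(\mathcal V_n\cap\mathcal E)\to0$ for each $\eta$. Fix

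$$0<\delta<\eta/4,\qquad D>1,\qquad\gamma=\eta/(2D),\qquad M\ge2/\gamma.$$

Constants $C$ below do not depend on $\delta,D,M$, and $n$ is large depending on them.

Call a lattice time $t$ *occupied* if some $X^n_i(t)$ lies in $[x-\eta,x+\eta]$. Call it *sparse* if $(x-D,x)$ or $(x,x+D)$ contains fewer than two of the points $X_i^n(t)$.

If $t$ is neither, let $Y^+$ and $Y^-$ be the nearest curves above and below $x$ at time $t$. Both have neighbours on each side. Let $u$ be the first later lattice time with $Y^+(u)\le x$ or $Y^-(u)\ge x$, and put $T=N(u-t)$. If $T\le2\delta N$, call $t$

* *fast* if $T\le M$;
* *gradual* if $T>M$ and the $\lfloor\gamma T\rfloor$ lattice times just before $u$ are all occupied;
* *abrupt* otherwise.

Suppose a curve meets $\Sigma$ at time $u_*$. Since the curves are ordered, every lattice time in $[u_*-\delta,u_*)$ is of one of these five kinds. So on $\mathcal V_n$ there are at least $\delta N/2$ such times in $[s_1-\delta,s_2]$. We count each kind.

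*Occupied times.* Let $\mathcal O$ be the set of occupied times in $[s_1-\eta/2,s_2+\eta/2]$. By (3) and bounded convergence,

$$\mathbb E[1_{\mathcal E}|\mathcal O|/N]\le\int_{s_1-\eta}^{s_2+\eta}\mathbb P\big(\mathcal E,\ \xi^n_t([x-\eta,x+\eta])>0\big)\,dt\to0.$$

*Gradual times.* If $t$ is gradual, the maximal run of consecutive elements of $\mathcal O$ containing $u-1/N$ has length $L\ge\gamma T/2$. So $t$ is among the $2L/\gamma$ lattice times preceding that run. Summing over runs, there are at most $2|\mathcal O|/\gamma$ gradual times.

*Sparse times.* By (H1) and Fatou's lemma, their expected number divided by $N$ has upper limit at most

$$\rho(D)=\int_{s_1-1}^{s_2+1}\mathbb P\big(\min\{\xi_t((x-D,x)),\xi_t((x,x+D))\}<2\big)\,dt.$$

By (H2), $\rho(D)\to0$ as $D\to\infty$.

*Fast times.* Bernoulli steps and downward geometric steps are $O(\varepsilon)$, so $M$ of them cannot cover the distance $\eta$. An upward geometric crossing within $M$ steps has probability $o(1)$ by (H3). So the expected number of fast times is $o(N)$.

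*Abrupt times.* Fix $t$. Suppose first that $Y^+$ crosses at $u$. Condition on its label, on $u$, on $I$ and all other curves, and on $Y^+$ outside $(t,u)$. The only extra information about $Y^+$ inside $(t,u)$ is that it exceeds $x$ at lattice times. Its conditional law therefore has the form in Lemma 1.

The lower barrier is at most $x+O(\varepsilon)$ in rescaled units. Indeed $Y^-<x$ at all lattice times of $[t,u]$, including $u$, where $Y^-(u)<Y^+(u)\le x$. The chord runs from a point of $(x,x+D)$ to a point of $[x-O(\varepsilon),x]$. So Lemma 1 applies with $\lambda=\eta/(2\varepsilon)$.

During the last $\gamma T$ steps the chord is at most $x+\eta/2$. Thus $t$ can be abrupt only if $Y^+$ exceeds its chord by more than $\eta/2$. We have $M<T\le2\delta N$ and $S\le p_nT+D/\varepsilon+O(1)$, and hence $TS|\log q|\le C$. The conditional probability is therefore at most $C(\delta^2+D^4M^{-2})$.

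If $Y^-$ crosses, use the second half of Lemma 1. The upper barrier is at least $x-O(\varepsilon)$. In the geometric case $Y^-(u)$ may overshoot $x$ by a large amount. However, the interior values lie below the level $x$, which rises in lattice coordinates. So their conditional law is unchanged if the endpoint is lowered to the first lattice site at or above that level. The same bound follows.

Altogether,

$$\tfrac\delta2\limsup_n\mathbb P(\mathcal V_n\cap\mathcal E)\le\rho(D)+C(\delta^2+D^4M^{-2}).$$

Let $M\to\infty$, then $D\to\infty$, then $\delta\to0$. ∎

### 2.4 Uniform convergence

**Lemma 3.** *Almost surely every $X_i$ is finite everywhere. For each $i$, $X^n_i\to X_i$ in probability, uniformly on compact sets.*

*Proof.* Call a horizontal segment with rational endpoints *free* if it misses $\mathcal Z$. We claim that for each fixed segment $\Sigma$,

$$\mathbb P(\Sigma\text{ is free},\ H^n\not\equiv H\text{ on }\Sigma)\to0. \tag{4}$$

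By compactness, a free $\Sigma$ is joined to $(t_0,0)$ by a finite staircase of free segments and vertical connections at rational times. We may take each connection, and $(t_0,0)$, interior to the relevant segments. There are countably many possible staircases, so it suffices to fix one and work on the event that its segments are free.

With probability tending to $1$, $H^n$ is constant along each segment, by Lemma 2. Across a connection at time $t$, the increment of $H^n([t],\cdot)$ eventually equals that of $H(t,\cdot)$. Finally $H^n([t_0],0)=H(t_0,0)=0$. This proves (4).

Fix $i$, a time interval $[-L,L]$ and a tolerance. By continuity we can cover $[-L,L]$ by finitely many intervals, over each of which $X_i$ is trapped between two free segments whose heights have arctangents within the tolerance. One of the heights may be $\pm\infty$. There are countably many such systems, so (4) gives

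$$\arctan X^n_i\to\arctan X_i\quad\text{in probability, uniformly on compact sets}. \tag{5}$$

It remains to prove finiteness on $[-L,L]$. This property does not depend on the anchor, so take $t_0>L$. Resampling inside $[-L,L]$ then preserves the labels. Covering $[-L,L]$ by finitely many free segments shows that some $X_j$ is bounded above there.

For $Q\ge1$ and $Q'\ge12Q$, apply Lemma 1 to $X_i^n$ between the times $[-L]$ and $[L]$, with $\lambda=Q'/\varepsilon$. Passing to the limit by (5) gives

$$\mathbb P\Big(\sup_{[-L,L]}X_{i-1}<Q,\ \ |X_i(\pm L)|<Q,\ \ \sup_{[-L,L]}X_i>Q+Q'\Big)\le C_L\,(Q')^{-4}.$$

Let $Q'\to\infty$ and then $Q\to\infty$. Almost surely, if $X_{i-1}$ is bounded above on $[-L,L]$, so is $X_i$. By induction and ordering, all curves are bounded above. The lower bound is symmetric. ∎

### 2.5 The Gibbs property

Fix $i\le j$ and $[s,t]\not\ni t_0$, and let $G=\min_{[s,t]}(X_{j+1}-X_{i-1})$. Along a subsequence the convergence in Lemma 3 is almost sure. On $\{G>0\}$ we pass to the limit as in [CH].

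Unconstrained uniform bridges with the endpoints of $X^n_i,\dots,X^n_j$ converge to independent Brownian bridges of variance $\sigma^2$. For Bernoulli paths this is the invariance principle for sampling without replacement [B, Theorem 24.1]. A geometric bridge is a sheared Bernoulli bridge, so that case follows. The normalized weight $q^{\sum\mathsf x}$ is bounded and tends to $1$ in probability, because the area has range $O(N^2)$ and fluctuations $O(N^{3/2})$.

By (H2) the limiting endpoints are strictly ordered. So on $\{G>0\}$ the Brownian bridges are strictly ordered between $X_{i-1}$ and $X_{j+1}$ with positive probability. Touching without crossing has probability zero: given the other Fourier coefficients of a bridge, at most one value of its first coefficient produces a given such contact. Hence the discrete resampling laws converge to the Brownian one on $\{G>0\}$.

Take limits in the discrete Gibbs identity, tested against a bounded continuous function multiplied by $\min(G,1)$. This proves the Brownian Gibbs property for the block $i,\dots,j$ on $\{G>0\}$.

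By local finiteness and Dini's theorem, $\min_{[s,t]}(X_{m+1}-X_{-m-1})>0$ for all large $m$. Applying the above to the blocks $-m,\dots,m$ shows that no two curves touch on $[s,t]$. Thus $G>0$ almost surely for every block. Touching does not depend on the anchor, so the curves never touch. Theorem C is proved. ∎

## 3. The Pearcey process

**Proposition 4.** *The Pearcey process has a version satisfying (H2). Almost surely, for every $L$, we have $\xi_t([-L,L])=0$ for all large $t$.*

*Proof.* **Continuity.** We use Kolmogorov's criterion, as was done for other extended kernels in [PS, KT]. Let $f$ be smooth and supported in a compact interval $\mathcal J$. Let $t=s+\delta$ with $0<\delta\le1$, and put $\Delta=\xi_t(f)-\xi_s(f)$. Let $\varrho$ be the $C^4$ norm of $R$ on $([s,t]\times\mathcal J)^2$. We claim that

$$\mathbb E\Delta^4\le C_f(\varrho+\varrho^4)\,\delta^2. \tag{6}$$

On $L^2(\{s,t\}\times\mathcal J)$, let $\Phi$ be multiplication by $\phi=e^{-\lambda f}-1$ at time $s$ and by $\psi=e^{\lambda f}-1$ at time $t$. Write $K=R-P$, where $P$ is the heat kernel term. Since $(\Phi P)^2=0$,

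$$I+\Phi K=(I-\Phi P)(I+\mathsf MR),\qquad\mathsf M=\Phi+\Phi P\Phi,$$

and the first factor has determinant $1$. So for small $\lambda$,

$$\log\mathbb Ee^{\lambda\Delta}=\sum_{m\ge1}\frac{(-1)^{m-1}}m\operatorname{tr}(\mathsf MR)^m. \tag{7}$$

The $m$th term is $O(\lambda^m)$. All estimates below are for the coefficients of $\lambda,\dots,\lambda^4$.

The kernel of $\mathsf M$, paired with a smooth function $F$, gives

$$\mathcal L(F)=\int\phi(x)F(s,x;s,x)\,dx+\int\psi(x)F(t,x;t,x)\,dx+\iint\phi(x)\,\mathsf n_\delta(x-y)\,\psi(y)F(s,x;t,y)\,dx\,dy.$$

Because $\phi+\psi+\phi\psi=0$, Taylor's formula gives $|\mathcal L(F)|\le C\delta\|F\|_{C^2}$. Now $\operatorname{tr}(\mathsf MR)^m$ is $\mathcal L^{\otimes m}$ applied to a cyclic product of $m$ copies of $R$. So it is $O(\delta^m\varrho^m)$.

For $m=1$ we need the next order. Write $F_1,F_2$ for the derivatives in the two time arguments. Then

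$$\mathcal L(F)=\delta\int\Big[\psi F_1-\phi F_2+\tfrac12\phi\,\partial_y^2\big(\psi(y)F\big)\Big](s,x;s,x)\,dx+O(\delta^2\|F\|_{C^4}).$$

Take $F(s,x;t,y)=R(t,y;s,x)$. By (1), $F_1=\frac12F_{xx}$ and $F_2=-\frac12F_{yy}$. The bracket becomes

$$\tfrac12\big[\psi(F_{xx}-F_{yy})+\phi(\psi''F+2\psi'F_y)\big].$$

Integrating by parts along the diagonal gives $\int\psi(F_{xx}-F_{yy})=\int(\psi''F+2\psi'F_y)$. Since $1+\phi=e^{-\lambda f}$, we obtain

$$\operatorname{tr}(\mathsf MR)=\frac\delta2\int\big[(\lambda f''+\lambda^2f'^2)F+2\lambda f'F_y\big]\,dx+O(\delta^2\varrho).$$

The main term is quadratic in $\lambda$. By (7), the first two cumulants of $\Delta$ are $O(\delta)$, and the third and fourth are $O(\delta^2)$. The constant for the $j$th cumulant is $C_f(\varrho+\varrho^j)$. This proves (6).

Apply Kolmogorov's criterion to a countable dense family of test functions $f$. Point measures form a vaguely closed set, so we obtain a vaguely continuous version.

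**The gap.** Let $s,t\in[m,m+1]$ with $m\ge1$, and deform $\mathsf X$ to the hyperbola $w^2=m+iv$, $v\in\mathbb R$. On the contours, $|z-w|\ge1$ and

$$\operatorname{Re}V_{t,y}(z)\le-|z|^4/4,\qquad-\operatorname{Re}V_{s,x}(w)\le-m^2/4-v^2/4+|x||w|. \tag{8}$$

Hence $\varrho=O(e^{-m^2/5})$. Choose $f\ge1_{[-L,L]}$. We have $\mathbb E\xi_m(f)=O(e^{-m^2/5})$, and Kolmogorov chaining in (6) gives the same bound for $\mathbb E\sup_{[m,m+1]}|\xi_t(f)-\xi_m(f)|^4$. So $\mathbb P(\sup_{[m,m+1]}\xi_t(f)\ge1)$ is summable in $m$, and Borel–Cantelli applies.

**Infinitely many atoms.** Simplicity and the absence of an atom at $0$ hold because the correlation measures have densities. For the rest, we check that the sine process appears far from the origin.

Fix $t$. Put $x=L^3+\alpha/L$ and $y=L^3+\beta/L$, with $\alpha,\beta$ bounded and $L\to\infty$. Rescale $z$ and $w$ by $L$. The exponent in $z$ becomes $L^4\varphi(z)+L^2tz^2/2-\beta z$, where $\varphi(z)=-z^4/4-z$.

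Move the $w$-contour to the rays of arguments $\pm\pi/3,\pm2\pi/3$, and the $z$-contour to $\operatorname{Re}z=\frac12$. They cross transversally at $z_\pm=e^{\pm i\pi/3}$. For all real $v$,

$$\operatorname{Re}\varphi(\tfrac12+iv)+\tfrac38=-\tfrac14(v^2-\tfrac34)^2,\qquad\operatorname{Re}\varphi(vz_\pm)+\tfrac38=\tfrac18(v-1)^2(v^2+2v+3).$$

Let $d(\cdot)$ be the distance to $\{z_+,z_-\}$. The integrand is then bounded by $Ce^{-cL^4(d(z)^2+d(w)^2)}/|z-w|$, so the double integral tends to $0$. What remains is the residue at $z=w$:

$$L^{-1}R(t,x;t,y)\to\frac1{2\pi i}\int_{z_-}^{z_+}e^{(\alpha-\beta)w}\,dw=e^{(\alpha-\beta)/2}\,\frac{\sin\big(\sqrt3(\alpha-\beta)/2\big)}{\pi(\alpha-\beta)},$$

locally uniformly. So the rescaled points near $L^3$ converge to a sine process, which has infinitely many points. Therefore $\xi_t([0,\infty))=\infty$ almost surely. The symmetry $R(s,-x;t,-y)=R(s,x;t,y)$ handles the other half-line. ∎

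## 4. Skew plane partitions

### 4.1 The kernel

Let $n_d=\#\{j:m_j>d\}$. Set $\pi=0$ outside the box, and set $y_j(d)=+\infty$ for $j\le n_d$. If $\lambda(d)$ is the partition on diagonal $d$, then $y_{n_d+l}(d)=\lambda_l(d)-l-n_d$. With $m$ running over half-integers, define

$$G_{d,y}(z)=z^{-y}\,\frac{\prod_{j\le a}(1-e^{rm_j}/z)}{\prod_{d<m<b}(1-ze^{-rm})}.$$

Away from $0$ and $\infty$, this function has simple zeros $e^{rm_j}$ for $m_j<d$, and simple poles $e^{rm}$ for $d<m<b$ with $m\notin\{m_j\}$. It has order $-(a+y)$ at $0$.

By [OR1, Theorem 1] or [OR2, Theorem 2], the points $(d,y_j(d))$, $j>n_d$, form a determinantal process with kernel

$$K_r(d_1,y_1;d_2,y_2)=\frac1{(2\pi i)^2}\oint\!\!\oint\frac{G_{d_1,y_1}(z)}{G_{d_2,y_2}(w)}\,\frac{dz\,dw}{z(z-w)}. \tag{9}$$

The contours are circles with $|z|<e^{r(d_1+1/2)}$ and $|w|>e^{r(d_2-1/2)}$. They satisfy $|z|>|w|$ if $d_1\ge d_2$, and $|z|<|w|$ otherwise. We have only shifted the particles and conjugated the kernel: $G_{d,y}$ is a constant multiple of $z^{-n_d-y}\Phi_-(z,d)/\Phi_+(z,d)$ in the notation of [OR2].

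### 4.2 Contours for an arbitrary wall

Let $z_0=e^\theta$ and $\chi=g(\theta,\tau)$. Define

$$U(z)=\int\log|1-e^s/z|\,\nu(ds)-\int_\tau^B\log|1-ze^{-s}|\,ds-\chi\log|z|+\text{const},\qquad U(z_0)=0.$$

Since $\nu$ has bounded density, $U$ is continuous from the Riemann sphere to $[-\infty,\infty]$, and finite except possibly at $0$ and $\infty$.

**Lemma 5.** *We have $\kappa>0$, $A+\chi>0$, $\nu((\theta,\tau))>0$ and $\nu((\theta,B])<B-\tau$. There are three piecewise linear simple arcs from $z_0$, lying in the open upper half-plane except for their endpoints:*

* *one leaves at angle $\pi/4$, ends in $(e^\tau,\infty)$, and has $U>0$;*
* *one leaves at angle $\pi/2$, ends at $\infty$, and has $U<0$;*
* *one leaves at angle $3\pi/4$, ends at $0$, and has $U>0$.*

*The inequalities hold at every point of the arcs except $z_0$.*

*Proof.* Follow the extended real line to the right from $z_0$. The signed measure $\Delta U/2\pi$ on the sphere consists of five successive blocks, each of one sign:

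1. the image of $\nu$ under $s\mapsto e^s$, on $(z_0,e^\tau]$;
2. minus the image of $ds-\nu$, on $[e^\tau,e^B]$;
3. an atom $B-\tau+\chi$ at $\infty$;
4. an atom $-(A+\chi)$ at $0$;
5. the image of $\nu$ on $[e^{-A},z_0)$, which is nonzero.

Near $z_0$, $U=\operatorname{Re}S$, where $S(z_0)=0$ and $zS'(z)=g(\log z,\tau)-\chi$. Since $\Delta U\neq0$, the function $S$ vanishes at $z_0$ to a finite order $\ell\ge4$. Take short segments from $z_0$ at the angles $j\pi/\ell$, $0\le j\le\ell$, tilting the first and last slightly into the upper half-plane. The sign of $U$ alternates from one segment to the next.

Each component of $\{U<0\}$ meets the support of the positive part of $\Delta U$. Otherwise $U$ would be superharmonic on it with zero boundary values, and hence nonnegative. Likewise each component of $\{U>0\}$ meets the support of the negative part.

So the $j$th segment extends, without $U$ vanishing, to a point $e_j$ of the corresponding support. We use $U(\bar z)=U(z)$ to reflect this path into the upper half-plane. We then push it off the real axis and erase loops, obtaining a simple crosscut.

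Consecutive crosscuts meet only at $z_0$, since $U$ has opposite signs on them. By planarity, $e_0,\dots,e_\ell$ occur in strictly increasing order along the extended line. Consecutive $e_j$ belong to blocks of opposite signs, so their block numbers strictly increase. There are only five blocks. Hence $\ell=4$, and $e_j$ belongs to block $j+1$.

In particular block 1 is nonzero, and $U<0$ on the first segment, which gives $\kappa>0$. Block 4 is negative, which gives $A+\chi>0$. The three middle crosscuts are the required arcs, after moving $e_1$ slightly to the right.

Finally, let $\omega(s)=-h'(s)=1/(4\sinh^2(s/2))$. The equation $\partial_ug=0$ reads

$$\int_{s<\tau}\omega(s-\theta)\,\nu(ds)=\int_\tau^B\omega(s-\theta)\,\big(ds-\nu(ds)\big).$$

The left side exceeds $\omega(\tau-\theta)\,\nu((\theta,\tau))$. The right side is at most $\omega(\tau-\theta)\big(B-\tau-\nu([\tau,B])\big)$. So $\nu((\theta,B])<B-\tau$. ∎

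Join each arc to its complex conjugate. Truncate the second by a large circle and the third by a small circle, closing both across the negative axis. This gives positively oriented loops $\mathcal C_+$, $\Gamma$ and $\mathcal C_-$, in the order of the lemma.

Put $z_r=e^{\theta_r}$. Inside a small fixed disc about $z_0$, move the vertex of $\Gamma$ to $z_r$ and the vertices of $\mathcal C_\pm$ to $z_r(1\pm\varepsilon)$, keeping the pieces straight. Then $\mathcal C_-$ is inside $\Gamma$, and $\mathcal C_+$ is outside. Both are at distance at least $c\varepsilon$ from $\Gamma$.

For $rd$ near $\tau$, the loop $\mathcal C_-$ encloses $0$ and the zeros of $G_{d,y}$ to the left of $z_r$. The loop $\mathcal C_+$ encloses the other $k-n_d$ zeros. The only pole of $G_{d,y}$ inside $\Gamma$ is $0$. Write $\mathcal C=\mathcal C_-\cup\mathcal C_+$.

### 4.3 Asymptotics

The *rescaled coordinates* $(t,x)$ of a lattice point $(d,y)$ are defined by

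$$d=d_r-Nt,\qquad y=\chi_r/r+p_rNt+x/\varepsilon.$$

Let $\mathcal H(d,y)=\#\{j\ge1:y_j(d)\ge y\}-k$.

**Proposition 6.**

(a) *The rescaled particles converge to the Pearcey process at any finite set of times.*

(b) *$\mathbb E\mathcal H$ and $\mathbb E\mathcal H^2$ converge, uniformly for bounded $(t,x)$, to continuous functions $E_1(t,x)$ and $E_2(t,x)$. Moreover $E_2(t,0)\to0$ as $t\to+\infty$.*

*Proof.* **Estimates.** Let $(t,x)$ be bounded and write $G=G_{d,y}$. For complex $u$ near $\theta$, comparing a sum with an integral gives

$$\partial_u\log G(e^u)=r^{-1}g_r(u,rd)-y+O(1).$$

Since $rN^2=O(1)$, this equals

$$r^{-1}\big(g_r(u,\tau_r)-\chi_r\big)+Nt\big(h(\tau_r-u)-p_r\big)-x/\varepsilon+O(1).$$

Put $v=u-\theta_r$ and recall that $h'=-h(1+h)$. The first two terms are $-\varepsilon^{-4}v^3$ and $t\varepsilon^{-2}v$, each multiplied by $1+o(1)+O(v)$. Integrating, we find for $z=z_r(1+\varepsilon Z)$ in the disc that

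$$\Big|\log\frac{G(z)}{G(z_r)}-V_{t,x}(Z)\Big|\le\big(o(1)+C\varepsilon|Z|\big)(1+|Z|^4). \tag{10}$$

Take the disc small enough. Inside it, $|G/G(z_r)|$ on $\Gamma$ and $|G(z_r)/G|$ on $\mathcal C$ are then at most $Ce^{-c|Z|^4}$.

Outside the disc, $r\log|G/G(z_r)|\to U$ uniformly on $\Gamma$ and $\mathcal C_-$, since these stay away from the zeros and poles. The loop $\mathcal C_+$ stays away from the zeros, but may pass among the poles. Replace each pole term $-\log|1-we^{-rm}|$ by its minimum with a large constant. The truncated sums converge uniformly, and the limiting truncation error is uniformly small because the densities are bounded. So $r\log|G/G(z_r)|\ge U-o(1)$ uniformly on $\mathcal C_+$.

By Lemma 5, both ratios are therefore $O(e^{-c/r})$ on their contours outside the disc. Dominated convergence now applies to all the integrals below. In the variable $Z$, the contours tend to $i\mathbb R$ and to two wedges that can be deformed to $\mathsf X$.

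**(a)** Write $G_i=G_{d_i,y_i}$. Since $A+\chi>0$, the function $1/G_2$ is regular at $0$.

If $d_1\ge d_2$, shrink the $w$-contour in (9) to small circles about the zeros of $G_2$, and move the $z$-contour to $\Gamma$. The residues at $z=w$ integrate to zero, because $G_1/G_2$ is a Laurent polynomial. Then enlarge the circles to $\mathcal C$.

If $d_1<d_2$, shrink the $z$-contour about $0$, deform the $w$-contour to $\mathcal C$, and expand the $z$-contour to $\Gamma$. It crosses $\mathcal C_-$. In both cases,

$$K_r=\frac1{(2\pi i)^2}\int_{\mathcal C}\int_\Gamma\frac{G_1(z)}{G_2(w)}\frac{dz\,dw}{z(z-w)}-\frac{1_{d_1<d_2}}{2\pi i}\int_{\mathcal C_-}\frac{w^{y_2-y_1-1}\,dw}{\prod_{d_1<m<d_2}(1-we^{-rm})}.$$

Conjugate by $G_2(z_r)/G_1(z_r)$ and divide by the lattice spacing $\varepsilon$. Let the rescaled coordinates of the first and second points tend to $(t,y)$ and $(s,x)$. By (10), the double integral tends to $R(s,x;t,y)$.

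After conjugation, the single integral is the probability that a sum of $d_2-d_1$ independent geometric variables equals $y_1-y_2$. Their means are $h(rm-\theta_r)=p_r+O(rN)$. So the sum has mean $p_r(d_2-d_1)+O(1)$ and variance asymptotic to $(t-s)\varepsilon^{-2}$. For $s<t$, the local limit theorem gives the limit $\mathsf n_{t-s}(x-y)$.

Thus, at fixed times, the correlation functions converge locally uniformly. Hadamard's bound shows that they determine the limit law, which proves (a).

**(b)** The number of finite particles at or above $y$ on diagonal $d$ is $\mathcal H+k-n_d$. Its mean is $\operatorname{tr}Q$ and its variance is $\operatorname{tr}Q-\operatorname{tr}Q^2$, where $Q$ is the restriction of $K_r$ to those sites.

Evaluate the $w$-integral in (9) by residues at the zeros $\zeta$ of $G=G_{d,y}$:

$$Q(y_1,y_2)=\sum_\zeta\Big(\frac1{2\pi i}\oint\frac{G(z)z^{y-y_1-1}}{z-\zeta}\,dz\Big)\frac{\zeta^{y_2-y}}{G'(\zeta)}.$$

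Interchange the two factors and sum a geometric series. The powers of $Q$ then have the same traces as the powers of the finite matrix

$$\mathsf T(\zeta,\zeta')=\frac1{2\pi i\,G'(\zeta)}\oint\frac{G(z)\,dz}{(z-\zeta)(z-\zeta')}.$$

Let $\mathsf E$ be the same matrix with contour $\Gamma$. The integrand is regular at the zeros unless $\zeta=\zeta'$, when its residue at $\zeta$ is $G'(\zeta)$. Hence $\mathsf T=\mathsf E+\mathsf P$, where $\mathsf P$ is the diagonal projection onto the $k-n_d$ zeros inside $\mathcal C_+$. It follows that

$$\mathbb E\mathcal H=\operatorname{tr}\mathsf E,\qquad\operatorname{Var}\mathcal H=\operatorname{tr}\mathsf E-2\operatorname{tr}\mathsf{PE}-\operatorname{tr}\mathsf E^2.$$

Here

$$\operatorname{tr}\mathsf E=\frac1{(2\pi i)^2}\int_{\mathcal C}\int_\Gamma\frac{G(z)}{G(w)}\frac{dz\,dw}{(z-w)^2},$$

and $\operatorname{tr}\mathsf{PE}$ is the same integral with $\mathcal C_+$ in place of $\mathcal C$. Similarly,

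$$\operatorname{tr}\mathsf E^2=\frac1{(2\pi i)^4}\int_{\mathcal C^2}\int_{\Gamma^2}\frac{G(z)G(z')}{G(w)G(w')}\,\frac{dz\,dz'\,dw\,dw'}{(z-w)(z-w')(z'-w)(z'-w')}.$$

These forms are invariant under the substitution $z=z_r(1+\varepsilon Z)$. So they converge, locally uniformly in $(t,x)$, to the same integrals with $e^{V_{t,x}}$, $i\mathbb R$ and $\mathsf X$ in place of $G$, $\Gamma$ and $\mathcal C$. The limits are continuous. By (8), at $x=0$ they are $O(e^{-t^2/5})$ as $t\to+\infty$. ∎

### 4.4 The hypotheses of Theorem C

Take $\mathsf x_i(l)=y_{k+1-i}(d_r-l)$ for $|i|,|l|\le r^{-3/4}$. All the corresponding cells lie in the skew shape. Indeed, uniformly over these diagonals $d$,

$$r(a-k)\to\nu((-\infty,\theta)),\qquad r(k-n_d)\to\nu((\theta,\tau)),\qquad r(b-d-k)\to B-\tau-\nu((\theta,B]),$$

and the three limits are positive by assumption and Lemma 5.

Monotonicity of $\pi$ is exactly the geometric ordering condition. So this is a geometric $q$-Gibbs family, with $|\log q|=r=O(N^{-2})$ and $\sigma^2=1$. Its rescaling is (2).

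By Proposition 6(b), at a fixed time the rows visible in a bounded window have tight labels $j-k$. They therefore belong to the family with probability tending to $1$, and Proposition 6(a) gives (H1). Proposition 4 gives (H2).

For (H3), let $y$ be the first site on diagonal $d=d_r-Nt$ with rescaled position at least $x$. The variable $\mathcal H(d-1,y)-\mathcal H(d,y)$ is nonnegative, and it is at least $1$ on the event in (H3). Its expectation tends to $0$ locally uniformly, by Proposition 6(b).

### 4.5 A cusp exists

We need one example to construct $\mathcal P$. Let $\mu$ be a square of side $\lfloor1/r\rfloor$, let $B=2$, and let $A>1$ be close to $1$. Then $\nu$ is Lebesgue measure on $[-A,-1]\cup[0,1]$. For $u\in(-1,0)$, the equation

$$\partial_ug=\int_\tau^2\omega(s-u)\,ds-\int\omega(s-u)\,\nu(ds)=0$$

has a unique solution $\tau(u)\in(u,2)$, smooth in $u$. The second integral diverges as $u\to-1$ or $u\to0$, so $\tau(u)-u\to0$ there. For $A$ close to $1$ we have $\partial_ug(-\frac12,0)>0$, and hence $\tau(-\frac12)>0$. So $\tau(u)$ has an interior maximum at some $\theta$. Differentiating the equation there gives $\partial_u^2g=0$, so $(\theta,\tau(\theta))$ is a cusp.

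## 5. Proofs of Theorems A and B and Corollary D

**Theorem A.** Apply Theorem C to the example of §4.5. The continuous version of the Pearcey process consists of finite, continuous, non-touching curves. Write $X^{(t_0)}$ for these curves anchored at $t_0$.

By Proposition 4, no curve meets the level $0$ at large times. So $X^{(t_0)}$ does not depend on $t_0$ once $t_0$ exceeds a finite random time. Call the common value $\mathcal P$. Proposition 4 also gives $\mathcal P_0(t)\to-\infty$ and $\mathcal P_1(t)\to+\infty$. Moreover

$$\mathbb P(X^{(t_0)}\ne\mathcal P)\to0\qquad(t_0\to+\infty). \tag{11}$$

For $t_0>t$, the ensemble $X^{(t_0)}$ has the Brownian Gibbs property on $[s,t]$. This says that its law is invariant under the resampling kernels. Such invariance passes to the total variation limit (11).

For uniqueness, take any line ensemble with the two stated properties. At rational times its point measures have the same law as the continuous version, so their masses on bounded sets are locally bounded in time. Continuity of the curves extends this bound to all times. Together with the ordering, it gives vague continuity. The ensemble is therefore the labelling of §2.2, up to a shift, and the behaviour as $t\to+\infty$ fixes the shift. So it is a fixed measurable function of $(\xi_t)_{t\in\mathbb Q}$, and its law is determined. ∎

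**Theorem B.** By §4.4 and Theorem C, $X^r$ anchored at $[t_0]$ converges to $X^{(t_0)}$. Anchoring changes the labels in (2) only if $\mathcal H\ne0$ at the first site with nonnegative rescaled position at time $[t_0]$. The upper limit of this probability is at most $E_2(t_0,0)$. Let $t_0\to+\infty$, and use Proposition 6(b) and (11). ∎

**Corollary D.** Bernoulli families remain Bernoulli under the reversals $\mathsf x(l)\mapsto\mathsf x(-l)+l$ and $\mathsf x(l)\mapsto l-\mathsf x(l)$, with relabelling if needed. So the orientation of the cusp does not matter.

Choose $\delta>0$ so that the disc of radius $10\delta n$ about the cusp lies in $n\mathfrak P$. Let $J$ be the set of times within $\delta n$ of the cusp. Keep the paths whose position at the first time of $J$ is within $3\delta n$ of the position of the cusp, and number them upward. They include every path seen in a bounded rescaled window.

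This selection uses only the first time of $J$. Since the tiling is uniform, the selected paths form a Bernoulli $1$-Gibbs family. Hypothesis (H1) is the theorem of [HYZ] stated in §1.2, and (H2) is Proposition 4. Theorem C gives the first assertion. The second follows from (11) by a diagonal argument. ∎
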